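\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,mathtools,booktabs,enumitem}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Hh}{\mathbb H}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\HP}{\mathbb{HP}}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fp}{\mathfrak p}
\newcommand{\cX}{\mathcal X}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\sh}{\mathsf h}
\newcommand{\sm}{\mathsf m}
\newcommand{\sv}{\mathsf v}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Ad}{\operatorname{Ad}}
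\newcommand{\im}{\operatorname{Im}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\grad}{\operatorname{grad}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Positive curvature on two-primary homotopy spheres]{Structure groups of higher rank and positive sectional curvature on two-primary homotopy spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a twisted sphere defined by a conjugation-equivariant map
into a compact connected classical group has a metric of positive
sectional curvature, provided the fixed subspace of the representation is
large enough.  This applies to the exotic Kervaire spheres of dimensions
$21$, $37$, $45$ and $53$.  We also prove that, for every $k\geq3$, the
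two-primary part of $bP_{4k}$, whose order is at least $2^{2k-2}$, has a
subgroup of index at most $(4k)^3$ consisting of positively curved spheres.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Theta_n$ be the group of oriented homotopy $n$-spheres, $n\geq5$.
An element of $\Theta_n$ has a metric of positive scalar curvature exactly
when its $\alpha$-invariant vanishes \cite{Hitchin,Stolz}.  In dimensions
$7$ through $10$ the same condition is now known to give positive
sectional curvature \cite{HLY7,GG8,CDNZ,HLY9}, and one would like to know
whether it always does.

The first test in high dimensions is the subgroup $bP_{n+1}$ of spheres
bounding parallelizable manifolds.  All of its elements have positive
Ricci curvature \cite{Wraith}.  For $n=4k-1$ it is cyclic, generated by the
Milnor sphere $\Sigma_M$, and its two-primary part has order $2^{2k-2}$ for
even $k$ and $2^{2k-1}$ for odd $k$.  For $n=2l-1$ with $l$ odd, it has
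order at most two and is generated by the Kervaire sphere $K^n$, the
boundary of the plumbing of two tangent disc bundles of $S^l$ \cite{KM}.
This paper concerns the prime two in both cases.

We use the convention $R(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$ and
write $K(X,Y)=\ip{R(X,Y)Y}{X}$.  A manifold is called \emph{positively
curved} if it admits a smooth metric for which $K(X,Y)>0$ whenever $X,Y$
are linearly independent.

\subsection{Main results}

\begin{theorem}\label{thm:bP}
For every $k\geq3$, the group $bP_{4k}$ has a subgroup consisting of
positively curved spheres whose index $N_k$ satisfies:
\begin{enumerate}[label=\textup{(\roman*)}]
\item the largest power of two dividing $N_k$ is at most $(4k)^3$;
\item every prime factor of $N_k$ is at most $2k+1$.
\end{enumerate}
In particular, every sphere in $bP_{4k}$ of order
$2^a\leq 2^{2k-2}/(4k)^3$ is positively curved.
\end{theorem}

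\begin{theorem}\label{thm:Kervaire}
The Kervaire spheres of dimensions $21$, $37$, $45$ and $53$ are
positively curved.
\end{theorem}

These four spheres are exotic, since their dimensions are not of the form
$2^j-3$ \cite{Browder}.

Both results rest on one geometric theorem.  Let $G$ be a compact
connected Lie group with an invariant inner product on its Lie algebra
$\fg$.  A \emph{positive chain of length $r$} is a sequence of closed
subgroups
\[
 1=G_0\subset G_1\subset\dots\subset G_r=G
\]
such that linearly independent vectors in
$\fp_i=\fg_i\cap\fg_{i-1}^{\perp}$ never commute.  Equivalently, each
normal homogeneous space $G_i/G_{i-1}$ has positive curvature or is
one-dimensional.  The standard inclusions give positive chains of length
$m$ in $Sp(m)$ and of length $m-1$ in $SU(m)$ and $SO(m)$ \cite{Berger}.
Chains in two groups concatenate to a chain in their product.

Let $V$ be an orthogonal representation of $G$, with unit sphere $S(V)$,
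unit disc $D(V)$ and fixed subspace $V^G$.  A smooth map
$\theta:S(V)\to G$ is \emph{conjugation equivariant} if
$\theta(qy)=q\theta(y)q^{-1}$, and \emph{invariant} if
$\theta(qy)=\theta(y)$.  In both cases $F_\theta(y)=\theta(y)y$ is a
diffeomorphism with inverse $F_{\theta^{-1}}$.  Put
\[
 \Sigma_\theta=D(V)\cup_{F_\theta}D(V).
\]

\begin{theorem}\label{thm:geometry}
Suppose that $G$ has a positive chain of length $r$, that $\dim V\geq3$,
and that
\[
 \dim V^G\geq r-1.
\]
Then $\Sigma_\theta$ is positively curved for every
conjugation-equivariant $\theta:S(V)\to G$.  If $r=1$, the same holds for
every invariant $\theta$.
\end{theorem}

We fall short of a classification.  Theorem~\ref{thm:bP} does not reach
the Milnor sphere itself, and the hypothesis on $V^G$ limits
Theorem~\ref{thm:Kervaire} to finitely many dimensions.

\subsection{Related work}
The case $G=S^3$ of Theorem~\ref{thm:geometry} is known.  It originates in
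the two-disc construction of He, Liu and Yau \cite{HLY7}.  Equivariant
transitions are treated by Deng--Hu--Zhang \cite{DHZ} and Galaz-Garc\'ia
\cite{GG8}, invariant transitions in \cite{HLY9}, and both together by
Liu--Liu--Yau \cite{LLY}.  These arguments use the positive curvature of
the fiber $S^3$, which has no counterpart for a bi-invariant metric in
higher rank.  We keep their central idea, that a concave variation of the
size of a small fiber can dominate the curvature of a connection.  What is
added here is a way to curve the flat planes of the fiber.  Our proof is
self-contained and needs no gluing theorem, so it also gives a short proof
for $G=S^3$.  Deformation along subgroups goes back to Cheeger
\cite{Cheeger} and Eschenburg \cite{Eschenburg}.

The one exotic Kervaire sphere previously known to be positively curved is
$K^9$ \cite{CDNZ,HLY9}.  Our model for $K^{8m+5}$ is the pullback bundle of
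Speran\c ca and its symplectic reduction \cite{Speranca,CS}.  The natural
cohomogeneity-one action on an exotic Kervaire sphere preserves no metric
of nonnegative sectional curvature \cite{GVWZ}.

The closest earlier result to Theorem~\ref{thm:bP} is due to
Galaz-Garc\'ia \cite{GGinf}, who extended \cite{DHZ,CDZ} to obtain a
positively curved exotic $(4k-1)$-sphere whenever $k\geq3$ and $64\nmid k$.
He uses equivariant maps for $\R^3\oplus\Hh^{k-1}$.  The obstruction theory
there costs up to a factor of four for each cell, and the resulting lower
bound on the two-primary order does not grow with $k$.  We use invariant
maps for $\im\Hh\oplus\Hh^{k-1}$, for which a factor of four suffices to
double the number of cells.  Logarithmic bounds of this kind for stable
maps are familiar from the theory of James numbers \cite{Oshima}.

\subsection{Outline of the proof}
Section~\ref{sec:conventions} recognizes certain quotients as twisted
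spheres $\Sigma_\theta$.  Section~\ref{sec:degree} constructs a map
$\Sigma\CP^{2k+1}\to S^3$ whose degree $\mu$ contains only a small power of
two.  In Section~\ref{sec:bP} this map gives an invariant transition $b$,
and a signature calculation shows that
\[
 24\,\Sigma_b=\pm\frac{12k\mu}{4k^2-1}\,\Sigma_M .
\]
Section~\ref{sec:Kervaire} presents $K^{8m+5}$ by a transition with values
in $Sp(m)$ and with $\dim V^G=5$.

Section~\ref{sec:geometry} constructs the metrics.  We take a principal
$G$-bundle over a long convex hypersurface in $\R\oplus V$, with a
connection that is flat outside a fixed cap.  The inverse fiber metric on
$\fp_i$ is a large constant plus a linear function $\psi_i$ on
$\R\oplus V^G$.  The ambient gradients of these functions are pairwise
obtuse, so that the Gauss equation gives positive curvature to the flat
planes of the fiber.  On the cap all the $\psi_i$ are strongly convex.
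Elsewhere their failure to be convex is dominated by the curvature of the
hypersurface.  Section~\ref{sec:completion} completes the proofs, and the
appendix contains the curvature calculation.

\section{Homotopy spheres and clutching conventions}\label{sec:conventions}

\subsection{The group $bP_{4k}$}
Composition of orientation-preserving attaching maps represents addition
in $\Theta_n$.  If a homotopy $(4k-1)$-sphere $\Sigma$, $k\geq2$, bounds a
stably parallelizable manifold $Z$, then \cite{KM}
\begin{equation}\label{eq:KM}
 \Sigma=\tfrac18\sign(Z)\,\Sigma_M .
\end{equation}
For an invariant map $b:S(V)\to S^3$, the diffeomorphism $F_b$ preserves
orientation \cite[Lemma 2.2]{HLY9}, and $F_{b^j}=(F_b)^j$.  Hence
\begin{equation}\label{eq:powers}
 \Sigma_{b^j}=j\,\Sigma_b\qquad(j\in\Z).
\end{equation}

\subsection{Quotients of bundles}
Regard $\HP^1=S^4$ as the space of left quaternionic lines in $\Hh^2$.
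The Hopf map $S^7\to\HP^1$ is $h\mapsto\Hh h$.

\begin{lemma}\label{lem:recognition}
\begin{enumerate}[label=\textup{(\alph*)}]
\item Let $P\to S(\R\oplus V)$ be a principal right $G$-bundle with a
commuting left $G$-action $\star$ covering the linear action.  Suppose
that the fiber over each pole contains a point $p$ with $q\star p=pq$ for
all $q$.  Then $\star$ is free and $P/G_\star\cong\Sigma_\theta$ for a
conjugation-equivariant $\theta$.
\item Let $G=S^3$ and let $c:S(\R\oplus V)\to\HP^1$ be smooth and
invariant.  Then
\[
 \{(x,h)\in S(\R\oplus V)\times S^7:c(x)=\Hh h\}/S^3\cong\Sigma_b
\]
for an invariant $b$.  If $c$ is null-homotopic, so is the map
$\Sigma_b\to\HP^1$ induced by $\Hh h$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Average a connection over $\star$ and transport the two given points
along the meridians.  This gives sections $s_N,s_S$ over the hemispheres
with $q\star s_i(x)=s_i(qx)q$.  Over either hemisphere the quotient map is
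$s_i(x)v\mapsto v^{-1}x$.  On the equator write $s_S=s_N\theta$.  Then
$\theta$ is conjugation equivariant, and the two quotient coordinates
satisfy $y_S=\theta(y_N)y_N$.

(b) Lift $c$ horizontally to $S^7$ along the meridians from each pole.
The lifts $s_N,s_S$ are invariant, so $s_S=b\,s_N$ on the equator with $b$
invariant.  The quotient coordinate of $(x,vs_i(x))$ is $v^{-1}x$, and
$y_S=b(y_N)y_N$.  In both discs the map $\Hh h$ becomes $c$.  The radial
extension of $F_b$ preserves orbits.  It therefore gives a homeomorphism
$S(\R\oplus V)\to\Sigma_b$ under which $\Hh h$ corresponds to $c$.
\end{proof}

\section{Maps from suspended projective spaces}\label{sec:degree}

The degree of a map $\Sigma\CP^N\to S^3$ means its degree on
$\Sigma\CP^1$.  Let $Y=S^3\langle3\rangle$ be the three-connected cover of
$S^3$, and let $P^3(2)=S^2\cup_2e^3$.  We use the following theorem of
F.~R.~Cohen \cite{Cohen}: localized at two, $\Omega^2Y$ is a homotopy
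retract of $\Map_*(P^3(2),S^5)$.  The identity of $\Sigma P^3(2)$ has order
four.  Thus, for every finite complex $C$,
\begin{equation}\label{eq:Cohen}
 4\,[\Sigma^3C,Y]_{(2)}=0,
\end{equation}
because this group embeds in $[C\wedge\Sigma P^3(2),S^5]_{(2)}$.

\begin{proposition}\label{prop:degree}
For every $N\geq1$ there is a map $g:\Sigma\CP^N\to S^3$ of degree
$\mu>0$ such that every prime factor of $\mu$ is at most $N$ and the
largest power of two dividing $\mu$ is at most $4^{\lceil\log_2N\rceil}$.
\end{proposition}

\begin{proof}
Looping $BS^3\to K(\Z,4)$ gives a fiber sequence of loop maps
$\Omega S^3\to K(\Z,2)\to Y$.  We obtain an exact sequence of groups
\[
 [\Sigma\CP^N,S^3]\xrightarrow{\ \deg\ }\Z\longrightarrow
 \Gamma_N:=[\CP^N,Y].
\]
The group $\Gamma_N$ is filtered by subquotients of $\pi_{2j}(S^3)$,
$2\leq j\leq N$.  By Serre's theorems these are finite and have
$p$-torsion only for $p\leq j$.  Let $\mu$ be the order of the image of $1$
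in $\Gamma_N$.  It remains to bound its two-primary part.

The kernel of $\Gamma_{2a}\to\Gamma_a$ is a quotient of
$[\CP^{2a}/\CP^a,Y]$.  We claim that $\CP^{2a}/\CP^a$ is a triple
suspension up to homotopy.  For $a=1$ it is $S^4$.  For $a\geq2$, build the
desuspension one cell at a time, with cells of dimensions
$2a-1,2a+1,\dots,4a-3$.  Each attaching map is sought in $\pi_j$ of a
$(2a-2)$-connected complex with $j\leq4a-4$.  In this range suspension is
surjective by Freudenthal's theorem, which proves the claim.

By \eqref{eq:Cohen}, the two-primary part of the kernel has exponent
dividing four.  Since $\Gamma_1=0$, the two-primary part of the order of
any element of $\Gamma_{2^i}$ divides $4^i$.  Take
$i=\lceil\log_2N\rceil$ and restrict to $\CP^N$.
\end{proof}

\section{Identification of the spheres in $bP_{4k}$}\label{sec:bP}

Fix $k\geq3$ and $G=S^3$.  Put
\[
 W=\Hh^{k-1},\qquad U=\R\oplus\im\Hh,\qquad V=\im\Hh\oplus W.
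\]
The group acts by left multiplication on $W$ and on $\Hh^2$, and by
conjugation on $\im\Hh$.  Let $g$ and $\mu$ be given by
Proposition~\ref{prop:degree} for $N=2k+1$.

\begin{proposition}\label{prop:identification}
There is an invariant map $b:S(V)\to S^3$ such that, in $\Theta_{4k-1}$,
\[
 24\,\Sigma_b=\pm e_k\,\Sigma_M,\qquad
 e_k=\frac{12k\mu}{4k^2-1}\in\Z .
\]
\end{proposition}

The proof occupies the rest of this section.

\subsection{A closed manifold}
Let $S^U=U\cup\{\infty\}$, viewed as the linear sphere $S(\R\oplus U)$,
with hemispheres $D_0$ and $D_\infty$.  The manifold
\[
 \cX=S^U\times_GS(W\oplus\Hh^2)
\]
is an $S^4$-bundle over $\HP^k$.  Write its points as $[x,w,h]$.  On the
set $h\ne0$ put $\pi[x,w,h]=\Hh h\in\HP^1$.

For $x=(a,z)\in U$ with $z\neq0$, choose $q\in S^3$ with $q^{-1}zq=|z|i$.
The complex line through $q^{-1}(w,h)$, for left multiplication, does not
depend on $q$ and is invariant under $G$.  Using $a\in\R$ and
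$|z|\in(0,\infty)$ as suspension coordinates, and sending all remaining
points to the base point, we obtain a continuous map
$\cX\to\Sigma^2\CP^{2k+1}$.  It takes the fundamental class of a fiber
$S^4$ to a generator of $H_4$.  Composition with $\Sigma g$ gives
\[
 c:\cX\longrightarrow S^4=\HP^1,
\]
of degree $\pm\mu$ on the fibers and constant on the section $x=\infty$.
After a homotopy, $c$ is smooth and has the following properties:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $c$ is constant for $x$ in a neighborhood of $D_\infty$;
\item $c[x,w,h]=c[x,w/|w|,0]$ for $|h|\leq\frac12$;
\item on $\{h\neq0\}$, the map $(c,\pi)$ is transverse to the diagonal.
\end{enumerate}
Indeed, where (a) or (b) applies, $c$ is independent of the direction of
$h$, so (c) holds there.  A perturbation supported elsewhere gives (c)
everywhere.

The line $c[x,w,h]\subset\Hh^2$ and its orthogonal complement, with $G$
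acting by left multiplication, define real bundles $\zeta$ and
$\zeta^\perp$ of rank four over $\cX$.  The projection of $h$ is a section
of $\zeta^\perp$.  It is transverse to zero, by (c) if $h\neq0$ and by
linearity in $h$ if $h=0$.  Its zero set
\[
 \widehat Z=\{[x,w,h]:h\in c[x,w,h]\}
\]
is a closed oriented $4k$-manifold.

\begin{lemma}\label{lem:signature}
We have $\sign\widehat Z=\pm4k\mu/(4k^2-1)$.  The part
$Z'=\widehat Z\cap\{|h|\geq\frac14\}$ has the same signature.
\end{lemma}

\begin{proof}
Let $H$ be the quaternionic Hopf bundle pulled back from $\HP^k$, with
Chern roots $\pm t$.  Let $s\in H^4(\cX)$ be the Thom class of the vector
bundle with fiber $U$; it vanishes on the section at infinity.  Then
$s^2=0$ and $\ip{s\,t^{2k}}{[\cX]}=\pm1$, and $c$ pulls a generator of
$H^4(S^4)$ back to $\pm\mu s$.

Write $\Ad$ for the bundle with fiber $\im\Hh$.  Stably,
$T\HP^k=(k+1)H-\Ad$, and the vertical tangent bundle of $\cX$ is $\Ad$.
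With $y=\tanh t$ this gives
\[
 L(\cX)=(t/y)^{2k+2}.
\]
The complexification of $\zeta^\perp$ is the complex tensor product of $H$
with a quaternionic line bundle pulled back by $c$.  Hence $\zeta^\perp$
has formal roots $t+\tau$ and $t-\tau$, where $\tau^2=\pm\mu s$.  The same
holds for $\zeta$ with the opposite sign of $\tau^2$.  Since $\tau^4=0$,
\[
 \pm\frac{e(\zeta^\perp)}{L(\zeta^\perp)}
 =\tanh(t+\tau)\tanh(t-\tau)=y^2-\tau^2(1-y^4).
\]
Classes pulled back from $\HP^k$ integrate to zero over $\cX$.  The
signature theorem and $dt=dy/(1-y^2)$ therefore give
\begin{align*}
 \pm\sign\widehat Z
 &=\mu\Res_{t=0}\frac{t\,(1-y^4)}{y^{2k+2}}\,dt
  =\mu\Res_{y=0}\frac{(1+y^2)\operatorname{artanh}y}{y^{2k+2}}\,dy\\
 &=\mu\Bigl(\frac1{2k+1}+\frac1{2k-1}\Bigr).
\end{align*}

By (b), the closure of $\widehat Z\setminus Z'$ is the disc bundle of
$\zeta$ over $\cX_0=\{h=0\}$.  With $u=t^2$ we have
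$H^*(\cX_0;\Q)=\Q[u,s]/(u^{k-1},s^2)$.  The intersection form of the disc
bundle is $(\alpha,\beta)\mapsto\ip{\alpha\beta\,e(\zeta)}{[\cX_0]}$ on
$H^{2k-4}(\cX_0;\Q)$, where $\pm e(\zeta)=u\pm\mu s$.  For odd $k$ this
space is zero.  For $k=2j+2$ it has basis $u^j$, $su^{j-1}$.  The second
vector is isotropic and pairs nontrivially with the first.  In both cases
the signature is zero, and Novikov additivity finishes the proof.
\end{proof}

\subsection{A filling of the sphere}
The coordinates $(x,w,h/|h|)$ identify $\cX\cap\{|h|\geq\frac14\}$ with
$(S^U\times D)\times_GS^7$, where $D$ is a disc in $W$.  Write the linear
sphere $S(\R\oplus W)$ as $D\cup D'$ and put
\[
 \Delta=(S^U\times D)\cup(D_\infty\times D').
\]
After its corners are rounded, $\partial\Delta=\partial(D_0\times D')$ is
the linear sphere $S(U\oplus W)=S(\R\oplus V)$.  By (a), the map $c$
extends by a constant over $\Delta\times_GS^7$.  The map $\pi$ extends as
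the projection to $S^7/G$.  Set
\[
 Z=\{c=\pi\}\subset\Delta\times_GS^7 .
\]

\begin{lemma}\label{lem:filling}
The manifold $Z$ has the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\sign Z=\pm4k\mu/(4k^2-1)$.
\item The stable tangent bundle of $Z$ is pulled back by $\pi:Z\to S^4$.
\item $\partial Z\cong\Sigma_b$ for an invariant $b$, and
$\pi|_{\partial Z}$ is null-homotopic.
\end{enumerate}
\end{lemma}

\begin{proof}
Over $D_\infty\times D'$ the equation $c=\pi$ fixes the line $\Hh h$.
Thus $Z$ is obtained from $Z'$ by attaching the handle $D_\infty\times D'$
along $D_\infty\times\partial D'$.  Its index is $4k-4>2k$, so the trace of
the corresponding surgery has signature zero.  This proves (i).

The tangent bundle of $\Delta$ is stably and equivariantly the product
bundle with fiber $U\oplus W$.  Hence the stable tangent bundle of
$\Delta\times_GS^7$ is pulled back by $\pi$.  The normal bundle of $Z$ is
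$\pi^*TS^4$, which proves (ii).

By (a) and (b), the restriction of $c$ to $\partial\Delta\times_GS^7$ comes
from an invariant map $c_0:\partial\Delta\to S^4$, constant outside
$D_0\times\partial D$.  Fix $h_0\in S^7$.  The restriction of $c$ to
$D_0\times D\times\{h_0\}$ extends $c_0|_{D_0\times\partial D}$ and is
constant on $\partial D_0\times D$.  Hence $c_0$ is null-homotopic, and
(iii) follows from Lemma~\ref{lem:recognition}(b).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:identification}]
Homotope $\pi$ to a smooth map that is constant near $\partial Z$.  The
preimage of a small disc around a suitable regular value is a product
$B\times D^4$ in the interior of $Z$, with $B$ closed.  Let $Z_0$ be the
closure of its complement.  Trivialize the stable bundle of
Lemma~\ref{lem:filling}(ii) over the small disc and over its complement in
$S^4$.  This gives stable framings of $B$ and $Z_0$.  On $B\times S^3$ the
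framing of $Z_0$ is the product of that of $B$ and some stable framing of
$S^3$.

Since $\pi_3^s=\Z/24$, twenty-four copies of this framed $S^3$ bound a
stably framed four-manifold $Q$.  Glue $B\times Q$ to twenty-four copies of
$Z_0$, and join the remaining boundary components by one-handles.  The
result is stably parallelizable, with boundary $24\,\Sigma_b$.  The
manifold $B$ is stably parallelizable of positive dimension, so
$B\times D^4$ and $B\times Q$ have signature zero.  The signature of the
result is therefore $24\sign Z$.  By \eqref{eq:KM},
$24\,\Sigma_b=\pm3\sign(Z)\,\Sigma_M$.
\end{proof}

\section{Identification of the Kervaire spheres}\label{sec:Kervaire}

The next proposition follows from Speran\c ca's construction
\cite{Speranca,CS}.  The unitary analogue in dimension nine is used in
\cite{HLY9}.  We include a proof.

\begin{proposition}\label{prop:Kervaire}
For $m\geq1$ let $Sp(m)$ act on $V=\R^5\oplus\Hh^m\oplus\Hh^m$, trivially
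on $\R^5$ and by the standard representation on each $\Hh^m$.  Then
$K^{8m+5}\cong\Sigma_\theta$ for a conjugation-equivariant map
$\theta:S(V)\to Sp(m)$.
\end{proposition}

\begin{proof}
Put $l=4m+3$ and $\Hh^{m+1}=\R e_0\oplus\R^l$, so that $SO(l)$ is the
stabilizer of $e_0$ in $SO(l+1)$.  For $z\in S^{l-1}$ let $R(t,z)$ be the
rotation through the angle $t$ from $e_0$ towards $z$.  Define
$\tau(z)\in SO(l)$ by $\tau(z)x=2\ip zx z-x$.  Then
$R(\pi,z)=(-I)\,\tau(z)$ in $SO(l+1)$.  In particular $\tau$ is a clutching
function for $TS^l$.

Write $S^{2l-1}=A\cup B$, with $A=D^l\times S^{l-1}$ and
$B=S^{l-1}\times D^l$.  Choose a smooth function $\phi$ on $[0,1]$ equal to
$0$ near $0$ and to $\pi$ near $1$, and set
\[
 s_A(x,y)=R\bigl(\phi(|x|),\tau(y)x/|x|\bigr),\qquad s_B(x,y)=-I.
\]
Both maps are conjugation equivariant for the diagonal action of $SO(l)$.
The maps $s_Ae_0$ and $s_Be_0$ fit together to a smooth equivariant map
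$f:S^{2l-1}\to S^l$.  On
\[
 E=\{(p,T)\in S^{2l-1}\times SO(l+1):Te_0=f(p)\}
\]
let $SO(l)$ act by $q\star(p,T)=(qp,qT)$.  The maps $s_A,s_B$ are sections
of $E$, and on $A\cap B$ they differ by the involution $\tau(z)$, where
$z=\tau(y)x$.  As in Lemma~\ref{lem:recognition}(a), the quotient
$E/SO(l)_\star$ is obtained by gluing $A$ to $B$ along
$(x,y)\mapsto(\tau(z)x,\tau(z)y)$.

Put $F_1(x,y)=(\tau(y)x,y)$ and $F_2(x,y)=(x,\tau(x)y)$.  Using
$\tau(\tau(z)y)=\tau(z)\tau(y)\tau(z)$, one sees that the gluing map is
$F_1F_2F_1$.  The map $F_1$ extends over $A$.  Thus the quotient is
$A\cup_{F_1F_2}B$, which is the boundary $K^{2l-1}$ of the plumbing of two
disc bundles with clutching function $\tau$.

Let $P\subset E$ be given by $T\in Sp(m+1)$.  It is a principal right
$Sp(m)$-bundle over $S^{2l-1}$.  Since $Sp(m+1)$ is transitive on $S^l$,
\[
 SO(l+1)=SO(l)\,Sp(m+1),\qquad SO(l)\cap Sp(m+1)=Sp(m).
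\]
Hence $E=SO(l)\times_{Sp(m)}P$ and $P/Sp(m)_\star\cong K^{2l-1}$.  As a
representation of $Sp(m)$, we have $\R^l\oplus\R^l=\R\oplus V$.  Take as
poles the points $(\pm x_0,0)\in B$, where $x_0$ is a fixed unit vector.
Over both poles the point $T=-I$ satisfies the hypothesis of
Lemma~\ref{lem:recognition}(a).
\end{proof}

\section{Positively curved metrics}\label{sec:geometry}

Assume the hypotheses of Theorem~\ref{thm:geometry}.  For $\xi\in\fg$ let
$\xi_i$ be its component in $\fp_i$, and let $\xi^i=\xi_1+\dots+\xi_i$ be
its projection to $\fg_i$.  We call a pair $(\xi,\eta)$ \emph{flat} if
\[
 [\xi^i,\eta^i]=0\qquad\text{for }1\leq i\leq r.
\]
The parameters $\Lambda$, $\sigma$ and $\eps$ below are chosen in this
order.  The letters $c,C$ denote positive constants independent of all
three.

\subsection{Obtuse vectors}
Put
\[
 \sv_{ii}=|\xi_i\wedge\eta_i|,\qquad
 \sv_{ij}=|\xi_i\otimes\eta_j-\eta_i\otimes\xi_j|\quad(j<i).
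\]
Then $\sv=|\xi\wedge\eta|$ satisfies $\sv^2=\sum_{j\leq i}\sv_{ij}^2$.
Write $\R\oplus V=E\oplus W$, where $E=\R\oplus V^G$ and $W$ is its
orthogonal complement.  By hypothesis $d=\dim E\geq r$.

\begin{lemma}\label{lem:obtuse}
There are linearly independent vectors $v_1,\dots,v_r\in E$, of length at
most one, such that every flat pair satisfies
\[
 -\sum_{j\leq i}\ip{v_i}{v_j}\,\sv_{ij}^2\geq c\,\sv^2 .
\]
\end{lemma}

\begin{proof}
For a flat pair,
\[
 0=[\xi^i,\eta^i]-[\xi^{i-1},\eta^{i-1}]
  =[\xi_i,\eta_i]+\sum_{j<i}\bigl([\xi_i,\eta_j]-[\eta_i,\xi_j]\bigr).
\]
The $j$th summand has norm at most $C\sv_{ij}$.  Since the chain is
positive, compactness gives $\sv_{ii}\leq C|[\xi_i,\eta_i]|$.  Thus there
is $C_1\geq1$ with
\begin{equation}\label{eq:flat}
 \sv_{ii}^2\leq C_1\sum_{j<i}\sv_{ij}^2 .
\end{equation}
The $r\times r$ matrix with diagonal entries $1$ and all other entries
$-1/r$ is positive definite.  Since $d\geq r$, we can choose independent
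vectors with
\[
 |v_i|=a_i:=(2rC_1)^{-i},\qquad \ip{v_i}{v_j}=-a_ia_j/r\quad(i\neq j).
\]
For $j<i$ we have $a_ia_j/r\geq2C_1a_i^2$.  By \eqref{eq:flat}, the left
side of the desired inequality is at least
$C_1\sum_{j<i}a_i^2\sv_{ij}^2$.  A second application of \eqref{eq:flat}
bounds this below by $c\,\sv^2$.
\end{proof}

\subsection{A convex hypersurface}
Because the $v_i$ are independent, $E$ has a basis $e_1,\dots,e_d$ with
$\ip{e_a}{v_i}>0$ for all $a,i$.  For $(z,w)\in E\oplus W$ put
$t_a=\ip{e_a}z$, and for $0\leq\sigma\leq\frac12$ define
\[
 F_\sigma(z,w)=|w|^2+\sum_{a=1}^d\bigl(\exp t_a-\sigma t_a\bigr),
 \qquad M_\sigma=F_\sigma^{-1}(d).
\]
The function $F_\sigma$ is $G$-invariant and has positive definite
Hessian.  Its gradient
\[
 N=\Bigl(\sum_a(\exp t_a-\sigma)e_a,\ 2w\Bigr)
\]
is nonzero at the origin, which lies on $M_\sigma$.  For $\sigma>0$ the
function is proper, so $M_\sigma$ is a closed strictly convex hypersurface.
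In particular it is a standard sphere.  Give it the induced metric $g_M$,
and put
\[
 \mathbf n=N/|N|,\qquad \II=|N|^{-1}\Hess F_\sigma|_{TM_\sigma},\qquad
 \nu_i=\ip{v_i}{\mathbf n}.
\]
Since $\exp t-\sigma t\geq\frac12\exp t$, we have $|w|^2\leq d$ and
$\exp t_a\leq2d$ on $M_\sigma$.  Consequently
\begin{equation}\label{eq:global}
 |N|\leq C,\qquad -\frac{C\sigma}{|N|}\leq\nu_i\leq1,\qquad
 2|X_W|^2\leq|N|\,\II(X,X),
\end{equation}
where $X_W$ is the component in $W$ of a tangent vector $X$.

For $\Lambda\geq1$ define invariant functions on $M_\sigma$ by
$\psi_i=-\Lambda\ip{v_i}z$.  Their intrinsic derivatives satisfy
\begin{equation}\label{eq:psi}
 \Hess\psi_i=\Lambda\nu_i\,\II,\qquad
 \ip{\grad\psi_i}{\grad\psi_j}=\Lambda^2\bigl(\ip{v_i}{v_j}-\nu_i\nu_j\bigr).
\end{equation}

The tangent space of $M_\sigma$ at the origin is independent of $\sigma$
and is isomorphic to $V$ as a representation.  By the implicit function
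theorem there is a fixed closed ball $D\subset V$ over which a
neighborhood of the origin in $M_\sigma$ is an invariant graph, depending
smoothly on $\sigma\in[0,\frac12]$.  We identify this graph with $D$ and
call it the \emph{cap}.  If $D$ is small enough, then
\begin{equation}\label{eq:cap}
 \nu_i\geq c,\qquad \II\geq c\,g_M\qquad\text{on }D.
\end{equation}
From now on $\sigma>0$.

\subsection{The bundle and its metric}
Extend $\theta$ radially to $V\setminus\{0\}$.  Form a principal right
$G$-bundle $P\to M_\sigma$ by gluing $(M_\sigma\setminus\{0\})\times G$ to
$\operatorname{Int}D\times G$ along $(x,g)\mapsto(x,\theta(x)g)$.  In both
charts set
\[
 q\star(x,g)=
 \begin{cases}
 (qx,qg),&\theta\text{ conjugation equivariant},\\
 (qx,gq^{-1}),&\theta\text{ invariant}.
 \end{cases}
\]
This defines a free action.  The quotient coordinate is $g^{-1}x$ in the
first case and $gx$ in the second, and the change of quotient coordinates
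is $x\mapsto\theta(x)^{\mp1}x$.  Thus $P/G_\star$ is obtained from the
standard sphere $M_\sigma$ by removing a disc and regluing it by
$F_\theta^{\mp1}$.  By the disc theorem,
\begin{equation}\label{eq:quotient}
 P/G_\star\cong\Sigma_\theta .
\end{equation}

Fix a radial cutoff $\varrho$ supported in $\operatorname{Int}D$ and equal
to one near $0$.  In the first chart put
\[
 \omega=\Ad_{g^{-1}}(\varrho\,\theta^{-1}d\theta)+g^{-1}dg.
\]
Near $0$ this is the product connection of the second chart, so $\omega$
is a connection on $P$.  Its pullback by $q\,\star$ is $\omega$ in the
first case and $\Ad_q\omega$ in the second.  Its curvature $\Omega$ is
supported in the cap, and $|\Omega|+|D\Omega|\leq C$.

Now consider
\[
 \widehat P=P\times G_{r-1}\times\dots\times G_1,
\]
a principal bundle over $M_\sigma$ with group $G_r\times\dots\times G_1$.
Let $\omega_r=\omega$, and for $i<r$ let $\omega_i$ be the Maurer--Cartan
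form of $G_i$.  Put $f_i=\psi_i-\psi_{i+1}$, where $\psi_{r+1}=0$.  For
small $\eps>0$ define
\begin{equation}\label{eq:metric}
 \chi_i=\eps^{-1}+f_i,\qquad
 g_\eps=g_M+\sum_{i=1}^r\chi_i^{-1}\ip{\omega_i}{\omega_i}.
\end{equation}
The action $\star$ on the factor $P$ is isometric.  For $i<r$, so is the
action of $G_i$ given by
\[
 q\cdot(\dots,g_{i+1},g_i,\dots)=(\dots,g_{i+1}q^{-1},qg_i,\dots),
\]
where $g_r$ denotes the point of $P$.  These actions commute; recall that
$r=1$ in the invariant case.  Together they form a free action.  The map
$(g_r,\dots,g_1)\mapsto g_r\cdots g_1$ and \eqref{eq:quotient} identify its
quotient with $\Sigma_\theta$.  By O'Neill's formula \cite{ONeill}, it
suffices to show that $g_\eps$ has positive curvature on the planes
orthogonal to the orbits.  We may work at points with
$g_{r-1}=\dots=g_1=1$, since every orbit contains one.

Describe a tangent vector at such a point by its projection
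$X\in TM_\sigma$ and the elements $\chi_i^{-1}\omega_i\in\fg_i$.
Orthogonality to the orbits of $G_{r-1},\dots,G_1$ says that these elements
are the projections $\xi^i$ of a single $\xi\in\fg$.  Denote the vector by
$(X,\xi)$.  Orthogonality to the $\star$-orbit says that
\begin{equation}\label{eq:horizontal}
 \ip X{aw}+\ip\xi{\omega(a^\star)}=0\qquad\text{for all }a\in\fg,
\end{equation}
where $a^\star$ is the action field.  The solutions form a vector bundle
$\mathcal S$ over $P$ that does not depend on $\eps$.  Outside the cap,
$\omega(a^\star)$ is $\Ad_{g^{-1}}a$ or $-a$.  There $\xi$ is a linear
function of $X$, and \eqref{eq:global} gives
\begin{equation}\label{eq:momentum}
 |\xi|^2\leq C|w|^2|X_W|^2\leq C|N|\,\II(X,X).
\end{equation}

\subsection{Curvature}
Let $(X,\xi)$ and $(Y,\eta)$ be independent vectors in a fiber of
$\mathcal S$, and put
\[
 \sh=|X\wedge Y|,\qquad \sm=|X\otimes\eta-Y\otimes\xi|.
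\]
We apply Proposition~\ref{prop:curvature} to $\widehat P$.  Since
$\sum_if_i\ip{\xi^i}{\eta^i}=\sum_i\psi_i\ip{\xi_i}{\eta_i}$, the value of
$K$ on this pair is
\begin{equation}\label{eq:expansion}
 \frac14\sum_i\chi_i^3\,\bigl|[\xi^i,\eta^i]\bigr|^2
 -\frac32\chi_r\ip{\Omega(X,Y)}{[\xi,\eta]}+\cQ+O(\eps),
\end{equation}
where $\cQ=K_M(X,Y)+\cH+\cG+\cE$ does not depend on $\eps$.  For fixed
$\Lambda$ and $\sigma$, the remainder is uniform on bounded pairs.  By the
Gauss equation and \eqref{eq:psi},
\begin{align*}
 K_M(X,Y)&=\II(X,X)\,\II(Y,Y)-\II(X,Y)^2,\\
 \cH&=\frac\Lambda2\sum_i\nu_i\bigl(|\eta_i|^2\II(X,X)
       -2\ip{\xi_i}{\eta_i}\II(X,Y)+|\xi_i|^2\II(Y,Y)\bigr),\\
 \cG&=-\frac{\Lambda^2}4\sum_{j\leq i}
       \bigl(\ip{v_i}{v_j}-\nu_i\nu_j\bigr)\sv_{ij}^2 .
\end{align*}
The term $\cE$ vanishes outside the cap, and on the cap
\[
 |\cE|\leq C\bigl(\sh\sm+\sm^2+\sh\sv+\Lambda\sm\sv\bigr).
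\]
A change of basis of the plane multiplies each of these terms by the
square of its determinant.

\begin{proposition}\label{prop:Q}
If $\Lambda$ is sufficiently large and then $\sigma>0$ is sufficiently
small, $\cQ>0$ for every independent pair in $\mathcal S$ such that
$(\xi,\eta)$ is flat.
\end{proposition}

\begin{proof}
\emph{On the cap.}  By \eqref{eq:cap} we have $K_M\geq c\,\sh^2$ and
$\cH\geq c\Lambda\sm^2$.  All products $\nu_i\nu_j$ are positive, so
Lemma~\ref{lem:obtuse} gives $\cG\geq c\Lambda^2\sv^2$.  Put
$S=\sh^2+\Lambda\sm^2+\Lambda^2\sv^2$, which is positive for an independent
pair.  Each of $\sh\sm$, $\sm^2$, $\sh\sv$ and $\Lambda\sm\sv$ is at most
$\Lambda^{-1/2}S$.  Therefore
\[
 \cQ\geq(c-C\Lambda^{-1/2})\,S.
\]
Fix $\Lambda$ so that the coefficient is positive.  This choice does not
depend on $\sigma$.

\emph{Outside the cap.}  Here $X$ and $Y$ are independent, and we may take
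them to be orthonormal for $\II$.  Then $K_M(X,Y)=1$.  By
\eqref{eq:momentum} and \eqref{eq:global},
\[
 |\xi|^2+|\eta|^2\leq C|N|,\qquad \sv^2\leq C|N|^2\leq C|N|.
\]
Also $\nu_i\geq-C\sigma/|N|$ and $\nu_i\nu_j\geq-C\sigma/|N|$.  It follows
that $\cH\geq-C\Lambda\sigma$ and, by Lemma~\ref{lem:obtuse}, that
$\cG\geq-C\Lambda^2\sigma$.  Hence $\cQ\geq1-C\Lambda^2\sigma$, which is
positive for small $\sigma$.
\end{proof}

\section{Completion of the proofs}\label{sec:completion}

\begin{proof}[Proof of Theorem~\ref{thm:geometry}]
Fix $\Lambda$ and $\sigma$ as in Proposition~\ref{prop:Q}.  The pairs in
$\mathcal S$ that are orthonormal for $|X|^2+|\xi|^2$ form a compact set
independent of $\eps$.  On this set put
$\beta=\sum_i|[\xi^i,\eta^i]|^2$.  The continuous function $\cQ$ is
positive where $\beta=0$.  Hence there are $A,\delta>0$ with
$\cQ+A\beta\geq\delta$ everywhere on the set.  Young's inequality gives
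\[
 \tfrac32\chi_r\bigl|\ip{\Omega(X,Y)}{[\xi,\eta]}\bigr|
 \leq\tfrac18\chi_r^3\bigl|[\xi,\eta]\bigr|^2
     +\tfrac92\chi_r^{-1}|\Omega(X,Y)|^2,
\]
and the last term is $O(\eps)$.  For small $\eps$ we have
$\frac18\chi_i^3\geq A$ for all $i$.  Then \eqref{eq:expansion} is at least
$\delta-O(\eps)>0$.  The quotient metric on $\Sigma_\theta$ therefore has
positive sectional curvature.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bP}]
The chain $1\subset S^3$ is positive.  Let $b$ be given by
Proposition~\ref{prop:identification}.  By \eqref{eq:powers} and
Theorem~\ref{thm:geometry}, every multiple of $e_k\Sigma_M$ is positively
curved.  These multiples form a subgroup of $bP_{4k}$ whose index $N_k$
divides $e_k$, and hence divides $12k\mu$.  Proposition~\ref{prop:degree}
gives (ii).  It also bounds the two-primary part of $N_k$ by
\[
 4k\cdot4^{\lceil\log_2(2k+1)\rceil}\leq4k\,(4k)^2,
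\]
which is (i).  The last assertion follows because $bP_{4k}$ is cyclic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Kervaire}]
We first check that $1\subset Sp(1)\subset\dots\subset Sp(m)$ is a positive
chain.  The space $\fp_i$ consists of the matrices
\[
 Z(x,q)=\begin{pmatrix}0&x\\-x^*&q\end{pmatrix},\qquad
 x\in\Hh^{i-1},\quad q\in\im\Hh .
\]
Suppose that $Z(x,q)$ and $Z(x',q')$ commute.  The upper left block gives
$xx'^*=x'x^*$, so $x,x'$ are dependent over $\R$.  After a change of basis
of the pair, $x'=0$.  The other blocks then give $xq'=0$ and $[q,q']=0$.
Thus either $q'=0$, or $x=0$ and $q,q'$ are dependent.  In both cases the
two matrices are dependent.

In Proposition~\ref{prop:Kervaire} we have $\dim V^G=5$.
Theorem~\ref{thm:geometry} therefore applies to $K^{8m+5}$ for $m\leq6$.
Take $m=2,4,5,6$.
\end{proof}

\begin{remark}
The principal right action induces an action of $G$ on $\Sigma_\theta$
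when $\theta$ is conjugation equivariant.  For $r>1$ our metrics need not
be invariant under it, since the subspaces $\fp_i$ need not be
$\Ad_G$-invariant.  Giving up this symmetry is what allows the functions
$\psi_i$ to be chosen independently of the connection.
\end{remark}

\appendix
\section{Connection metrics with several fiber radii}

Let $\widehat P\to M$ be a principal bundle over a compact Riemannian
manifold, with group a product of compact Lie groups.  Fix an invariant
product inner product on the Lie algebra, and a connection $\omega$ with
curvature $\Omega$.  Let $f$ be the endomorphism of the Lie algebra that
acts on the $i$th factor by a smooth function $f_i$ on $M$.  Put
\[
 \chi=\eps^{-1}+f,\qquad g_\eps=g_M+\ip{\chi^{-1}\omega}{\omega}.
\]
In this appendix $\xi,\eta,\zeta$ lie in the Lie algebra of the whole
product, and $(X,\xi)$ denotes the vector with projection $X$ and
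$\omega=\chi\xi$.  Write $f_{\xi\eta}$ for the function $\ip{f\xi}\eta$ on
$M$.  Put $\sh=|X\wedge Y|$, $\sm=|X\otimes\eta-Y\otimes\xi|$ and
$\sv=|\xi\wedge\eta|$.  For the vectors used in
Section~\ref{sec:geometry}, these norms are bounded by constant multiples
of those defined there.

\begin{proposition}\label{prop:curvature}
As $\eps\to0$, uniformly on bounded pairs,
\begin{align*}
 K\bigl((X,\xi),(Y,\eta)\bigr)={}&
 \tfrac14\ip{\chi^3[\xi,\eta]}{[\xi,\eta]}
 -\tfrac32\ip{\Omega(X,Y)}{\chi[\xi,\eta]}\\
 &+K_M(X,Y)+\cH+\cG+\cE+O(\eps).
\end{align*}
Here
\begin{align*}
 \cH&=\tfrac12\Hess f_{\eta\eta}(X,X)-\Hess f_{\xi\eta}(X,Y)
       +\tfrac12\Hess f_{\xi\xi}(Y,Y),\\
 \cG&=\tfrac14|\grad f_{\xi\eta}|^2
       -\tfrac14\ip{\grad f_{\xi\xi}}{\grad f_{\eta\eta}}.
\end{align*}
The term $\cE$ is independent of $\eps$, and with $C$ depending only on the
dimensions,
\[
 |\cE|\leq C\bigl(|D\Omega|\,\sh\sm+|\Omega|^2(\sm^2+\sh\sv)
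                  +|\Omega|\,|df|\,\sm\sv\bigr).
\]
\end{proposition}

\begin{proof}
Put $\Phi(U,V)=\ip{\chi^{-1}U}V$, and define $\Omega_\xi X$ by
$\ip{\Omega_\xi X}Y=\ip{\Omega(X,Y)}\xi$.  For horizontal lifts $X,Y$ and
fundamental fields $U,V$, Koszul's formula gives
\begin{align*}
 \nabla_XY&=\nabla^M_XY-\tfrac12\Omega(X,Y),\\
 \nabla_XU=\nabla_UX&=\tfrac12\Omega_{\chi^{-1}U}X-\tfrac12\chi^{-1}(Xf)U,\\
 \nabla_UV&=\tfrac12[U,V]-\tfrac12\grad\Phi(U,V).
\end{align*}
Equivariance gives $U(\Omega(X,Y))=-[U,\Omega(X,Y)]$.  Differentiate these
formulas with $U,V,T$ constant, and then substitute $U=\chi\xi$,
$V=\chi\eta$, $T=\chi\zeta$.  We have $\chi^{-1}=O(\eps)$, and at the point
in question
\[
 \grad\Phi(U,V)=-\grad f_{\xi\eta},\qquad
 \Hess\Phi(U,V)=-\Hess f_{\xi\eta}+O(\eps).
\]
The six blocks of the curvature tensor are as follows:
\begin{align*}
 \ip{R(X,Y)Y}X&=K_M(X,Y)+O(\eps),\\
 \ip{R(X,Y)Z}U&=\tfrac12\ip{(D_Z\Omega)(X,Y)}\xi+O(\eps),\\
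 \ip{R(X,U)V}Y&=\tfrac12\Hess f_{\xi\eta}(X,Y)
   +\tfrac14\ip{\Omega_\eta X}{\Omega_\xi Y}\\
   &\qquad-\tfrac14\ip{\Omega(X,Y)}{\chi[\xi,\eta]}+O(\eps),\\
 \ip{R(X,Y)V}U&=\ip{R(X,U)V}Y-\ip{R(X,V)U}Y,\\
 \ip{R(U,V)T}X&=\tfrac14\ip{\Omega(\grad f_{\eta\zeta},X)}\xi
   -\tfrac14\ip{\Omega(\grad f_{\xi\zeta},X)}\eta,\\
 \ip{R(U,V)V}U&=\tfrac14\ip{\chi^3[\xi,\eta]}{[\xi,\eta]}+\cG .
\end{align*}
The fourth identity is the first Bianchi identity, and the sixth is the
Gauss equation for a fiber with a bi-invariant metric.  In the fifth, the
terms containing Lie brackets cancel because the form $X\Phi$ is
$\Ad$-invariant.

Expand $K(X+U,Y+V)$ according to the decomposition
\[
 (X+U)\wedge(Y+V)=X\wedge Y+(X\wedge V-Y\wedge U)+U\wedge V.
\]
The Hessian terms of the third block sum to $\cH$, and they cancel in the
fourth.  The expression $\ip{\Omega(X,Y)}{\chi[\xi,\eta]}$ occurs with
coefficient $-\frac12$ from the third block and $-1$ from the fourth.  The
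remaining terms of order zero make up $\cE$.  They are contractions of
pairs of the tensors $X\wedge Y$, $X\otimes\eta-Y\otimes\xi$ and
$\xi\wedge\eta$.  Those from the second, third, fourth and fifth blocks are
bounded by constant multiples of $|D\Omega|\sh\sm$, $|\Omega|^2\sm^2$,
$|\Omega|^2\sh\sv$ and $|\Omega||df|\sm\sv$, respectively.
\end{proof}

\end{document}
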